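\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theostar}{Theorem}
\renewcommand{\thetheostar}{\Alph{theostar}}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lev}{lev}

\title{On the diffuseness of lattices in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kionke and Raimbault proved that lattices in the classical Lie groups of rank one are virtually diffuse. We determine all virtually diffuse lattices in linear semisimple Lie groups: an irreducible lattice is virtually diffuse if and only if the real rank is one. This yields finitely presented, torsion-free linear groups which are not virtually diffuse, and a new proof that lattices of higher rank are not left-orderable.
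\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group. For $g\neq 1$ we call $x\in\Gamma$ a \emph{midpoint} of $gx$ and $g^{-1}x$. A \emph{ravel} is a non-empty finite set $A\subset\Gamma$ each of whose elements is a midpoint of two elements of $A$, and $\Gamma$ is \emph{diffuse} if it contains no ravel. The notion is due to B.~Bowditch \cite{Bow}, and the word ravel to S.~Kionke and J.~Raimbault \cite{KR}. Diffuse groups are torsion-free, and diffuseness passes to subgroups and to extensions. One has the implications
\[
\text{left-orderable}\implies\text{diffuse}\implies\text{unique products}.
\]
The last property implies the conclusion of Kaplansky's unit conjecture, which fails for general torsion-free groups by the work of G.~Gardam \cite{Gar}. The first implication cannot be reversed, as N.~Dunfield showed in an appendix to \cite{KR}.

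Residually finite hyperbolic groups virtually have unique products (T.~Delzant \cite{Del}) and are even virtually diffuse \cite{Bow}. In \cite{KR} virtual diffuseness was established for all lattices, uniform or not, in $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$ and $\mathrm{Sp}(n,1)$. Non-uniform lattices in $F_4^{-20}$ were left open there, and to our knowledge virtual diffuseness has not been decided for any irreducible lattice of higher rank. Here we settle all of these cases.

\subsection{Results}

\subsubsection{Lattices in semisimple Lie groups}

\begin{theostar}\label{thm:class}
Let $G$ be a non-trivial connected linear semisimple Lie group without compact factors. An irreducible lattice in $G$ is virtually diffuse if and only if $G$ has real rank one. An arbitrary lattice in $G$ is virtually diffuse if and only if it is virtually a direct product of lattices in simple Lie groups of real rank one.
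\end{theostar}

In rank one we follow the strategy of \cite{KR}, with a computation for unipotent isometries which covers the Cayley plane as well. The substance of the theorem lies in higher rank.

\subsubsection{Convex hulls in higher rank}

Call a subset of $\Gamma$ \emph{convex} if it contains every midpoint of two of its elements.

\begin{theostar}\label{thm:hull}
Let $G$ be a connected semisimple Lie group with trivial centre, without compact factors and of real rank at least two. Every irreducible lattice $\Gamma$ in $G$ is the convex hull of a finite subset.
\end{theostar}

\begin{corollary*}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with finite centre, without compact factors and of real rank at least two. Then every homomorphism from $\Gamma$ to a diffuse group is trivial. In particular, no finite-index subgroup of $\Gamma$ is diffuse.
\end{corollary*}

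The closest earlier result is the theorem of B.~Deroin and S.~Hurtado \cite{DH} that such lattices are not left-orderable, which followed special cases due to D.~Witte Morris \cite{Wit} and to L.~Lifschitz and Witte Morris \cite{LW}. Our proof does not use these results, so the corollary reproves them. Some hypothesis on the centre is needed, because torsion-free irreducible lattices in groups with a factor $\widetilde{\SL_2(\RR)}$ are left-orderable \cite{DH}.

If Theorem \ref{thm:hull} failed, the convex hulls of word balls would define a convex length function on $\Gamma$ with linear growth. We show that this function must grow linearly along typical singular geodesics of the symmetric space. Then we show that it cannot, because a typical singular geodesic passes through a place where inserting a suitable $\gamma\in\Gamma$ shortens it, and inserting $\gamma^{-1}$ shortens it too. Both steps rest on a concentration inequality, derived from a spectral gap by the argument of Gromov and Milman \cite{GM}. Passing from worst-case growth to typical growth is a theme of Brown, Fisher and Hurtado \cite{BFH}, although our method for it is different. Centralizers of singular elements are exploited in \cite{Laf}, \cite{BFH} and \cite{DH}. That a non-amenable transverse direction keeps the fluctuations of a distance small was observed for first passage percolation by Benjamini and Maillard \cite{BM}.

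\subsubsection{Groups which are not virtually diffuse}

Kionke and Raimbault asked for a finitely generated, or even finitely presented, torsion-free residually finite group which is not virtually diffuse, and they raised the same problem for linear groups. Finitely generated examples were found by A.~Ng \cite{Ng}, who records the finitely presented case as open, and by N.~Bengi and D.~Wise \cite{BW}, whose groups are not linear. The corollary answers both remaining questions. For the simplest examples we also give an independent, elementary proof.

\begin{theostar}\label{thm:SL}
For $n\ge3$ every finite-index subgroup of $\SL_n(\ZZ)$ contains a ravel. Thus the principal congruence subgroup of level $3$ in $\SL_3(\ZZ)$ is a finitely presented, torsion-free linear group which is not virtually diffuse.
\end{theostar}

\section{Convexity in groups}

\subsection{Convex hulls}

We write $\conv(Y)$ for the smallest convex set containing $Y\subset\Gamma$. It is obtained from $Y$ by repeatedly adjoining midpoints. Left translations, right translations and inversion preserve the midpoint relation, so they commute with $\conv$. Applying this to one factor at a time gives
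\begin{equation}\label{eq:prod}
\conv(Y)\conv(Z)\subset\conv(YZ).
\end{equation}

\begin{lemma}\label{lem:ravel}
Let $Y\subset\Gamma$ be finite and non-empty. If $sY\cup s^{-1}Y\subset\conv(Y)$ for some $s\ne1$, then $\Gamma$ contains a ravel.
\end{lemma}

\begin{proof}
By adjoining finitely many midpoints to $Y$ we reach a finite set $A$ containing $sY\cup s^{-1}Y$. The elements of $A\setminus Y$ are midpoints of elements of $A$ by construction, and $y\in Y$ is a midpoint of $sy$ and $s^{-1}y$.
\end{proof}

\subsection{Convex length functions}

Let $S$ be a finite symmetric generating set of $\Gamma$ containing $1$, with word length $|\cdot|_S$. A \emph{convex length function} is a function $r\colon\Gamma\to[0,\infty)$ such that $r(x)=r(x^{-1})\le|x|_S$, $r(xy)\le r(x)+r(y)$ and
\begin{equation}\label{eq:convex}
r(xy)\le\max\bigl(r(xgy),\,r(xg^{-1}y)\bigr)
\end{equation}
for all $x,y,g\in\Gamma$. We call $r$ \emph{tight} if for every $n$ there is an $x\in S^n$ with $r(x)=n$.

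\begin{lemma}\label{lem:length}
If $\Gamma$ is not the convex hull of a finite set, then it has a tight convex length function.
\end{lemma}

\begin{proof}
Put $r(x)=\min\{n\ge0: x\in\conv(S^n)\}$. This is symmetric and bounded by $|x|_S$. It is subadditive by \eqref{eq:prod}, and \eqref{eq:convex} holds because its sublevel sets are convex. If $r$ is not tight, then $S^{n+1}\subset\conv(S^n)$ for some $n$. In that case $S\conv(S^n)\subset\conv(S^{n+1})=\conv(S^n)$, whence $\conv(S^n)=\Gamma$.
\end{proof}

\subsection{Ravels in $\SL_3(\ZZ)$}

As in \cite{Wit}, we use Heisenberg subgroups. Write $[u]_n=\{u^k:|k|\le n\}$ and $[u,v]=uvu^{-1}v^{-1}$.

\begin{lemma}\label{lem:swap}
If $[u,v]$ commutes with $u$ and $v$, then $[v]_n[u]_n\subset\conv([u]_{3n}[v]_{3n})$.
\end{lemma}

\begin{proof}
Let $x=v^ju^i$ and $g=u^{3i}x^{-1}$. Then $gx=u^{3i}$, and the rule $u^av^b=v^bu^a[u,v]^{ab}$ gives $g^{-1}x=v^ju^{-2i}v^ju^i=u^{-i}v^{2j}$.
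\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SL}]
For some $N\geq1$ the subgroup contains the elementary matrices $u_1=e_{12}(N)$, $u_2=e_{23}(N)$ and $u_3=e_{31}(N)$. Lemma \ref{lem:swap} applies to any two of them. Put $Y_n=[u_1]_n[u_2]_n[u_3]_n$. Any word $W=(i_1,\dots,i_m)$ in the letters $1,2,3$ can be sorted by at most $m^2$ exchanges of adjacent letters. So Lemma \ref{lem:swap} and \eqref{eq:prod} give
\[
W_n:=[u_{i_1}]_n\cdots[u_{i_m}]_n\subset\conv(Y_{Cn}),\qquad C=m3^{m^2}.
\]
Let $q=\lceil\sqrt{n+1}\,\rceil$. An integer $k$ with $|k|\le n+1$ can be written as $k=N^3(aq+b)+c$ with $|a|,|b|\le q$ and $0\le c<N^3$, and then
\[
u_1^k=\bigl[[u_1^a,u_2^q],[u_3,u_1]\bigr]\,\bigl[[u_1^b,u_2],[u_3,u_1]\bigr]\,u_1^c .
\]
The same holds after a cyclic permutation of the indices. Hence there is a word $W$, independent of $n$, with $Y_{n+1}\subset W_{q+N^3}$. For large $n$ we have $C(q+N^3)\le n$, so $u_1^{\pm1}Y_n\subset Y_{n+1}\subset\conv(Y_n)$. Now apply Lemma \ref{lem:ravel}.
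\end{proof}

\subsection{Unique products}

Our arguments do not decide the following question.

\begin{question}
Does some finite-index subgroup of $\SL_3(\ZZ)$ have unique products?
\end{question}

By Theorem \ref{thm:SL}, a positive answer would give a non-diffuse group with unique products, as asked for in \cite[Question 1]{KR}. A negative answer would settle the problem of Bengi and Wise \cite{BW} whether finitely generated linear groups virtually have unique products.

\section{Lattices of higher rank}

In this section we prove Theorem \ref{thm:hull}. We fix $G$ and $\Gamma$ as in its statement, a generating set $S$, and a convex length function $r$ on $\Gamma$. We attach numbers $\Lambda_j\geq 0$ to $r$ and show that one of them is positive if $r$ is tight (Proposition \ref{prop:positive}), and that all of them vanish (Proposition \ref{prop:zero}).

\subsection{The drift of a length function}

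Let $(X,d)$ be the symmetric space of $G$. Choose $o\in X$ with trivial stabilizer in $\Gamma$, and let $K$ be its stabilizer in $G$. Let $m$ be the invariant probability measure on $\Gamma\bs G$. We use the following known facts.
\begin{enumerate}[(F1)]
\item The group $\Gamma$ is finitely generated, and $|\gamma|_S$ is at most a constant multiple of $d(o,\gamma o)$ \cite{LMR}.
\item The action of $G$ on $\Gamma\bs G$ has a strong spectral gap; see the introduction of \cite{KS}. By \cite{CHH}, this implies that some tensor power of $L^2_0(\Gamma\bs G)$ is weakly contained in the regular representation of $G$. Consequently no closed non-amenable subgroup of $G$ has almost invariant vectors in $L^2_0(\Gamma\bs G)$.
\item Unbounded one-parameter subgroups of $G$ act ergodically on $\Gamma\bs G$ \cite{Moo}.
\item The group $\Gamma$ contains an element whose projection to each simple factor is loxodromic (that is, $\RR$-regular) \cite{Pra}.
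\end{enumerate}

By (F1) we can rescale $d$ so that $r(\gamma)\le d(o,\gamma o)$. Consider finite chains of points in $X$, in which a step from $p$ to $q$ costs $d(p,q)$, and a step from $xo$ to $yo$ with $x,y\in\Gamma$ may instead be taken at the cost $r(x^{-1}y)$. Let $D(p,q)$ be the infimal cost of a chain from $p$ to $q$. Then $D$ is a $\Gamma$-invariant pseudo-metric with
\[
D\le d\qquad\text{and}\qquad D(xo,yo)=r(x^{-1}y).
\]
Put $\delta(p)=d(p,\Gamma o)$. Replacing $p$ and $q$ by nearest orbit points, we obtain from \eqref{eq:convex} that for all $\gamma\in\Gamma$
\begin{equation}\label{eq:Dconvex}
D(p,q)\le\max\bigl(D(p,\gamma q),D(p,\gamma^{-1}q)\bigr)+2\delta(p)+2\delta(q).
\end{equation}
For $g\in G$ define a function on $\Gamma\bs G$ by $F_g(\Gamma h)=D(ho,hgo)$. It satisfies
\begin{equation}\label{eq:subadd}
0\le F_g\le d(o,go),\qquad F_{gg'}(y)\le F_g(y)+F_{g'}(yg).
\end{equation}

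Let $\fa$ be a Cartan subspace such that $\exp(\fa)o$ is a maximal flat. Choose simple restricted roots $\alpha_j$, and let $\varpi_j\in\fa$ be the dual basis. The functions
\[
E_j(t)=\int F_{\exp(t\varpi_j)}\,dm\qquad(t\ge0)
\]
are continuous and subadditive, so the \emph{drifts} $\Lambda_j=\lim_{t\to\infty}E_j(t)/t$ exist.

\begin{lemma}\label{lem:conc}
There are $C,c>0$ such that for all $j$ and all $t,s\ge0$
\begin{equation}\label{eq:conc}
m\bigl(|F_{\exp(t\varpi_j)}-E_j(t)|>s\bigr)\le Ce^{-cs},
\end{equation}
and such that for all $s\geq0$ and all $v=\sum t_j\varpi_j$ with $t_j\ge0$
\begin{equation}\label{eq:upper}
m\Bigl(F_{\exp v}>\sum_jE_j(t_j)+s\Bigr)\le Ce^{-cs}.
\end{equation}
\end{lemma}

\begin{proof}
The centralizer of $\varpi_j$ contains the root groups of $\pm\alpha_i$ for $i\ne j$. As the rank is at least two, it is not amenable. By (F2) it has a compact subset $Q$, and there is an $\eps>0$, such that each $\phi\in L_0^2(\Gamma\bs G)$ is moved by at least $\eps\|\phi\|$ by some $l\in Q$. Take $\phi=1_Z-m(Z)$ for a set $Z$ with $m(Z)\le\frac12$. We find $l\in Q$ with
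\[
m(Z\cup Zl^{-1})\ge(1+\eps^2/4)\,m(Z).
\]
Write $F=F_{\exp(t\varpi_j)}$. Since $l$ commutes with $\exp(t\varpi_j)$ we have $|F(yl)-F(y)|\le2d(o,lo)\le b$, where $b$ depends only on $Q$. Let $u_*$ be a median of $F$. For $u\ge u_*$ and $Z=\{F>u\}$ we get
\[
m(F>u-b)\ge(1+\eps^2/4)\,m(F>u).
\]
Hence $m(F>u_*+kb)\le(1+\eps^2/4)^{-k}$ for all integers $k\geq0$. The lower tail is estimated in the same way. In particular $|u_*-E_j(t)|$ is bounded independently of $t$, and \eqref{eq:conc} follows. After a change of constants, \eqref{eq:upper} follows from \eqref{eq:conc}, \eqref{eq:subadd} and the invariance of $m$.
\end{proof}

\subsection{Tight length functions have positive drift}

\begin{prop}\label{prop:positive}
If $r$ is tight, then $\Lambda_j>0$ for some $j$.
\end{prop}

\begin{proof}
Assume that all $\Lambda_j$ vanish. Let $\cF$ be the Dirichlet domain of $\Gamma$ at $o$, and normalize the volume on $X$ so that $\cF$ has volume one. Define $\pi\colon X\to\Gamma$ almost everywhere by $p\in\pi(p)\cF$. Let $\kappa(p,q)$ be the multiple of $\exp(-d(p,q)^2)$ with $\int\kappa(p,q)\,dq=1$. We consider the Markov chain $(p_n)$ on $X$ with transition density $\kappa$ and with $p_0$ uniform in $\cF$. As $\kappa$ is symmetric and $G$-invariant, this chain is stationary modulo $\Gamma$.

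\smallskip
\emph{Step 1: an upper bound.} Modulo $\Gamma$ the pair $(p_0,p_n)$ has the law of $(ho,h\exp(v)o)$, where $\Gamma h$ has law $m$ and $v=\sum t_j\varpi_j$ is an independent random vector with $t_j\ge0$. The lengths of the steps are independent, identically distributed and have exponential moments. So there is a constant $C'$ with $\PP(d(p_0,p_n)>C'n)\le e^{-n}$. If $d(p_0,p_n)\le C'n$, then $\sum E_j(t_j)=o(n)$ uniformly, by our assumption. Thus \eqref{eq:upper} shows that for every $\eps>0$, all sufficiently large $n$ and all $s\ge0$
\begin{equation}\label{eq:walk}
\PP\bigl(D(p_0,p_n)>\eps n+s\bigr)\le Ce^{-cs}+e^{-n}.
\end{equation}

\smallskip
\emph{Step 2: hiding an element in the walk.} Let $\mu_n$ be the law of $\pi(p_n)$. It is invariant under inversion because $\kappa$ is symmetric. For an integer $T\ge1$ put
\[
\beta_T=\frac1T\sum_{a=0}^{T-1}\mu_a\otimes\mu_{T-1-a}.
\]
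This probability measure on $\Gamma\times\Gamma$ is invariant under inversion of either coordinate. For $x\in\Gamma$ let $\nu_{x,T}$ be its image under $(g,g')\mapsto gxg'$. We claim that
\begin{equation}\label{eq:hide}
\|\nu_{x,T}-\mu_T\|_1\to0\qquad(T\to\infty).
\end{equation}
Define $f(p,q)=1/\kappa(p,q)$ if $\pi(q)=\pi(p)x$, and $f(p,q)=0$ otherwise. Weighting the chain by $f(p_a,p_{a+1})$ replaces one step by a jump to a uniform point of $\pi(p_a)x\cF$. Therefore
\[
\nu_{x,T}(\gamma)=\mathbb E\Bigl[1_{\{\pi(p_T)=\gamma\}}\cdot\frac1T\sum_{a=0}^{T-1}f(p_a,p_{a+1})\Bigr].
\]
The function $f$ is $\Gamma$-invariant, and $f(p_a,p_{a+1})$ has mean one. The pairs $\pi(p_a)^{-1}(p_a,p_{a+1})$ form a stationary Markov chain, which is ergodic since $\kappa>0$. By the ergodic theorem the average tends to $1$ in $L^1$, and this proves \eqref{eq:hide}.

\smallskip
\emph{Step 3: the choice of constants.} Fix a bounded set $B\subset\cF$ of volume at least $63/64$, and a number $\kappa_0\in(0,1]$ with $\kappa\ge\kappa_0$ on $B\times B$. Put
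\[
\mu'_T(\gamma)=\PP(p_0\in B,\ p_T\in\gamma B),
\]
so that $\|\mu_T-\mu_T'\|_1\le1/32$. Choose an integer $R$ with $e^{-cR/2}<\kappa_0/16$. Then choose $T$ such that $e^{-T}<\kappa_0/16$ and $\|\nu_{x,T}-\mu_T\|_1\le1/32$ for all $x$ in the finite set $S^R$.

For $x\in S^R$ let $Z_x=\{\gamma:\nu_{x,T}(\gamma)\le2\mu_T'(\gamma)\}$. Outside $Z_x$ we have $\nu_{x,T}\le2(\nu_{x,T}-\mu'_T)$, so $\nu_{x,T}(\Gamma\setminus Z_x)\le1/8$. Let $W_x$ be the set of pairs $(g,g')$ for which all four products $g^{\pm1}xg'^{\pm1}$ lie in $Z_x$. It is invariant under inversion of either coordinate, and $\beta_T(W_x)\ge1/2$. The image of $\beta_T|_{W_x}$ under $(g,g')\mapsto gxg'$ is at most $2\mu'_T$.

\smallskip
\emph{Step 4: a lower bound.} Let $k\ge1$. By tightness there are $x_1,\dots,x_k\in S^R$ with $r(x_1\cdots x_k)=kR$. Given any $g_i,g_i'\in\Gamma$, we can apply \eqref{eq:convex} $2k$ times and find signs for which
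\[
r\bigl(g_1^{\pm1}x_1g_1'^{\pm1}\cdots g_k^{\pm1}x_kg_k'^{\pm1}\bigr)\ge kR.
\]
The $4^k$ changes of sign preserve the measure $\beta_T^{\otimes k}$ and the set $\prod W_{x_i}$, which has measure at least $2^{-k}$. Hence the tuples in this set with $r(g_1x_1g_1'\cdots g_kx_kg_k')\ge kR$ have measure at least $8^{-k}$. By Step 3,
\[
(\mu'_T)^{*k}\{\gamma:r(\gamma)\ge kR\}\ge16^{-k}.
\]
Put $n=k(T+1)-1$. Joining $k$ pieces of length $T$ by single steps within translates of $B$, we see that
\[
\PP(p_0\in B,\ p_n\in\gamma B)\ge\kappa_0^{k-1}(\mu'_T)^{*k}(\gamma).
\]
With $C_B=2\sup_{p\in B}d(o,p)$ it follows that $\PP(D(p_0,p_n)\ge kR-C_B)\ge(\kappa_0/16)^k$. Now use \eqref{eq:walk} with $\eps=R/(4T+4)$ and $s=kR/2$. For all large $k$ we obtain
\[
(\kappa_0/16)^k\le Ce^{-ckR/2}+e^{-kT},
\]
which contradicts the choice of $R$ and $T$.
\end{proof}

\subsection{Convex length functions have zero drift}

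\begin{prop}\label{prop:zero}
We have $\Lambda_j=0$ for all $j$.
\end{prop}

We assume the contrary throughout this subsection. The contradiction will follow from four lemmas.

\subsubsection{The choice of a direction}

Let $\lambda$ be the linear form on $\fa$ with $\lambda(\varpi_j)=\Lambda_j$. Each $\varpi_j$ is a non-negative combination of simple coroots, so there is a simple root $\alpha=\alpha_i$ with $\lambda(\alpha^\vee)>0$. We have
\[
\alpha^\vee=2\varpi_i-\sum_{j\ne i}c_j\varpi_j,\qquad c_j=-\alpha_j(\alpha^\vee)\ge0.
\]
Hence we can fix $\Lambda'$ with $\sum_{j\ne i}c_j\Lambda_j<2\Lambda'<2\Lambda_i$. Write $E=E_i$ and $a_t=\exp(t\varpi_i)$. The continuous function $E(t)-\Lambda't$ tends to infinity, so the set
\[
\cT=\{t\geq0: E(t-\sigma)\le E(t)-\Lambda'\sigma\ \text{ for all }0\le\sigma\le t\}
\]
is unbounded. Let $L$ be the centralizer of $\varpi_i$ in $G$. For $l\in L$ and $u\in\RR$ define
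\[
\theta(l,u)=\limsup_{t\in\cT,\ t\to\infty}m\bigl(F_{a_tl}>E(t)+u\bigr).
\]
By \eqref{eq:conc} we can fix $u_0\in\RR$ with
\begin{equation}\label{eq:start}
\theta(1,u_0)\ge9/10.
\end{equation}

\begin{lemma}\label{lem:short}
Let $Q\subset L$ be compact and $u\in\RR$. Then $\theta(b\exp(-\tau\alpha^\vee)b',u)\to0$ as $\tau\to+\infty$, uniformly in $b,b'\in Q$.
\end{lemma}

\begin{proof}
Let $t\in\cT$ with $t\ge2\tau$, and put $v=t\varpi_i-\tau\alpha^\vee=(t-2\tau)\varpi_i+\sum_{j\ne i}c_j\tau\varpi_j$. Since $b$ commutes with $a_t$, \eqref{eq:subadd} gives
\[
F_{a_tb\exp(-\tau\alpha^\vee)b'}(y)\le d(o,bo)+F_{\exp v}(yb)+d(o,b'o).
\]
Moreover
\[
E(t-2\tau)+\sum_{j\ne i}E_j(c_j\tau)\le E(t)-\Bigl(2\Lambda'-\sum_{j\ne i}c_j\Lambda_j\Bigr)\tau+o(\tau),
\]
where the error term does not depend on $t$. The lemma follows from \eqref{eq:upper}.
\end{proof}

\subsubsection{Inserting a lattice element}

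Let $U^\pm$ be the unipotent radicals of the two opposite parabolic subgroups with Levi factor $L$. Thus $a_{-t}u^+a_t\to1$ and $a_tu^-a_{-t}\to1$ as $t\to+\infty$, uniformly for $u^\pm$ in compact subsets of $U^\pm$. The product map is a diffeomorphism from $U^-\times L\times U^+$ onto an open set $\Omega\subset G$. We write $z=u^-(z)\lev(z)u^+(z)$ for $z\in\Omega$.

\begin{lemma}\label{lem:insert}
There is a constant $C_0$ with the following property. Let $z\in G$ be conjugate in $G$ to an element of $\Gamma$, and suppose that $z,z^{-1}\in\Omega$. Then for all $l\in L$ and $u\in\RR$
\[
\theta(l,u)\le\theta\bigl(\lev(z)\,l,\,u-C_0\bigr)+\theta\bigl(\lev(z^{-1})\,l,\,u-C_0\bigr)+\tfrac1{10}.
\]
\end{lemma}

\begin{proof}
Choose $R_0$ with $m\{\Gamma h:\delta(ho)>R_0\}\le1/20$, and put $C_0=4R_0+2$. Write $z=\omega_0^{-1}\gamma\omega_0$ with $\gamma\in\Gamma$.

On the open set $O_\gamma=\{\omega\in G:\omega^{-1}\gamma\omega\in\Omega\}$ define $\Psi_\gamma(\omega)=\omega\,u^-(\omega^{-1}\gamma\omega)$. If $\omega^{-1}\gamma\omega=u^-l'u^+$ and $\omega'=\omega u^-$, then
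\[
\omega'^{-1}\gamma^{-1}\omega'=(u^-)^{-1}(u^+)^{-1}l'^{-1}\in(u^-)^{-1}LU^+ .
\]
So $\Psi_\gamma$ is a diffeomorphism from $O_\gamma$ to $O_{\gamma^{-1}}$, with inverse $\Psi_{\gamma^{-1}}$.

Let $O$ be an open neighbourhood of $\omega_0$ with compact closure in $O_\gamma\cap O_{\gamma^{-1}}$. For $\omega\in O$ write $\omega^{-1}\gamma^{\pm1}\omega=u^-_\pm l_\pm u^+_\pm$. We take $O$ so small that $d(l_\pm lo,\lev(z^{\pm1})lo)\le1$ for all $\omega\in O$. Choose $\omega\in O$ at random according to Haar measure, choose $s\in[0,t]$ uniformly and independently, and set
\[
h=\omega a_{-s},\qquad h_\pm=\omega u^-_\pm a_{-s}=\Psi_{\gamma^{\pm1}}(\omega)\,a_{-s}.
\]
The law of each of $\Gamma\omega$ and $\Gamma\Psi_{\gamma^{\pm1}}(\omega)$ has a density $\phi$ with respect to $m$. The corresponding point $\Gamma h$ or $\Gamma h_\pm$ then has the density $y\mapsto\frac1t\int_0^t\phi(ya_s)\,ds$. By (F3) and the $L^1$ ergodic theorem, \emph{the laws of $\Gamma h$, $\Gamma h_+$ and $\Gamma h_-$ converge to $m$ in total variation as $t\to\infty$.}

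Put $p=ho$ and $q=ha_tlo=\omega a_{t-s}lo$. Then $\gamma^{\pm1}q=\omega u^-_\pm l_\pm u^+_\pm a_{t-s}lo$, so
\begin{align*}
d(p,h_\pm o)&=d(o,\,a_su^-_\pm a_{-s}\,o),\\
d(\gamma^{\pm1}q,\,h_\pm a_tl_\pm lo)&=d(a_{s-t}u^+_\pm a_{t-s}\,lo,\,lo).
\end{align*}
These distances tend to zero in probability as $t\to\infty$. Hence, with probability $1-o(1)$,
\[
D(p,\gamma^{\pm1}q)\le F_{a_t\lev(z^{\pm1})l}(\Gamma h_\pm)+2 .
\]
Also $\delta(p),\delta(q)\le R_0$ with probability at least $9/10-o(1)$, because the laws of $\Gamma h$ and $\Gamma ha_tl$ converge to $m$. When all of this holds, \eqref{eq:Dconvex} gives
\[
F_{a_tl}(\Gamma h)\le\max_\pm F_{a_t\lev(z^{\pm1})l}(\Gamma h_\pm)+C_0 .
\]
Take the probability that the left-hand side exceeds $E(t)+u$, and let $t\to\infty$ in~$\cT$.
\end{proof}

\subsubsection{The boundary of the big cell}

Write $G=G_1\times G'$, where $G_1$ is the simple factor to which $\alpha$ belongs. Then $U^\pm\subset G_1$ and $G'\subset L$. Let $P=MA_1N^+$ and $P^-=MA_1N^-$ be the opposite minimal parabolic subgroups of $G_1$ given by the positive and the negative roots. They are the stabilizers of points $\xi^+$ and $\xi^-$ of the flag manifold $G_1/P$. Two flags are \emph{opposite} if they form a pair in the open $G_1$-orbit of $(\xi^+,\xi^-)$. The flags opposite to a given one form an open dense set. The big cell $N^-P\subset\Omega$ consists of the $z\in G_1$ for which $z\xi^+$ is opposite to $\xi^-$. We note that
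\begin{equation}\label{eq:perturb}
\text{each $z\in G_1$ is a limit of $G_1$-conjugates $z_k$ of $z$ with $z_k^{\pm1}\in N^-P$.}
\end{equation}
Indeed, $N^+\xi^-$ is open, so there are $n_k\to1$ in $N^+$ such that $n_k\xi^-$ is opposite to both $z\xi^+$ and $z^{-1}\xi^+$. Take $z_k=n_k^{-1}zn_k$.

Let $w\in K\cap G_1$ represent the reflection in $\alpha$.

\begin{lemma}\label{lem:degen}
If $z_k\in N^-P$ converge to a point of $N^-wP$, then
\[
\lev(z_k)=b_k\exp(-\tau_k\alpha^\vee)\,b_k'
\]
with $b_k,b_k'$ bounded in $L$ and $\tau_k\to+\infty$. In particular $\theta(\lev(z_k)l,u)\to0$ for all $l\in L$ and $u\in\RR$.
\end{lemma}

\begin{proof}
Write $z_k\in N^-m_k\exp(H_k)N^+$ with $m_k\in M$ and $H_k=-\tau_k\alpha^\vee+H_k'$, where $\alpha(H_k')=0$. Let $Z$ be the centralizer of $\ker\alpha$ in $G_1$, and let $N^\pm_\alpha=N^\pm\cap Z$. Let $V^\pm\subset N^\pm$ be the subgroups corresponding to the roots not proportional to $\alpha$. The product map is a diffeomorphism from $V^-\times Z\times V^+$ onto an open subset of $G_1$. This subset contains both $N^-P$ and $N^-wP$, since $w\in Z$. Therefore $z_k=v_k^-y_kv_k^+$ with three convergent factors, and $y_k\in N_\alpha^-m_k\exp(H_k)N_\alpha^+$.

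The group $U^\pm$ is normal in $N^\pm$ and contains $N_\alpha^\pm$, and $N^\pm=U^\pm(N^\pm\cap L)$. It follows that
\[
\lev(z_k)=\lev(v_k^-)\,m_k\exp(H_k)\,\lev(v_k^+).
\]
The vector $H_k'$ is the image of $y_k$ under the continuous homomorphism $Z\to\ker\alpha$ given by the Langlands decomposition, so it is bounded.

It remains to show that $\tau_k\to+\infty$. Let $\mathfrak g_1$ and $\mathfrak n$ be the Lie algebras of $G_1$ and $N^+$. The line $\bigwedge^{\dim\mathfrak n}\mathfrak n$ is the highest weight space of $\bigwedge^{\dim\mathfrak n}\mathfrak g_1$, of weight $2\rho$ (the sum of the positive roots with multiplicities). Let $\chi(z)$ be the absolute value of the diagonal matrix coefficient of $z\in G_1$ on this line, with respect to the weight decomposition. Then $\chi(z_k)=e^{2\rho(H_k)}$, while $\chi$ vanishes on $N^-wP$ because $w$ does not fix $\rho$. Hence $\rho(H_k)\to-\infty$. As $\rho(\alpha^\vee)>0$, we get $\tau_k\to+\infty$. The last assertion follows from Lemma \ref{lem:short}.
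\end{proof}

\begin{lemma}\label{lem:both}
Suppose that $G_1$ has real rank at least two. There is a $\gamma\in\Gamma$ whose projection to $G_1$ is conjugate to an element $z$ with $z,z^{-1}\in N^-wP$.
\end{lemma}

\begin{proof}
We first show that $\mathcal C=N^-w\xi^+=P^-w\xi^+$ contains two opposite flags $\eta_1,\eta_2$. In the Weyl group of $G_1$, let $w_0$ be the longest element and $s$ the reflection in $\alpha$, and put $v=w_0s$. Then $\mathcal C=w_0Pv\xi^+$, so we have to show that
\[
Pw_0P\subset Pv^{-1}P\cdot PvP.
\]
For $x$ in the Weyl group and a simple reflection $s'$, the product $PxP\cdot Ps'P$ contains the double coset of the longer of $x$ and $xs'$ \cite[Ch.~IV, \S2]{Bou}. We have $v^{-1}=w_0s^*$ for the simple reflection $s^*=w_0sw_0$. Thus $v^{-1}s^*=w_0$, and $v^{-1}s'$ is shorter than $v^{-1}$ for all other $s'$. Multiply $Pv^{-1}P$ successively by the double cosets of the letters of a reduced word for $v$. The product contains $Pv^{-1}P$ until $s^*$ first occurs, and it contains $Pw_0P$ from then on.

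The letter $s^*$ does occur. The root system is irreducible of rank at least two, so at least two indivisible positive roots involve the simple root of $s^*$. They remain positive under any word that omits $s^*$. But $v$ makes all indivisible positive roots except one negative. This proves the existence of $\eta_1$ and $\eta_2$.

By (F4) there is a $\gamma\in\Gamma$ whose projection $\gamma_1\in G_1$ is loxodromic. Its attracting and repelling flags are opposite, so they equal $g\eta_1$ and $g\eta_2$ for some $g\in G_1$. Choose a flag $\xi$ opposite to $g\eta_1$, $g\eta_2$ and $g\xi^-$. Then $\gamma_1^n\xi\to g\eta_1$ and $\gamma_1^{-n}\xi\to g\eta_2$. As the orbit of $(\eta_1,\eta_2)$ is open, for large $n$ we can write
\[
(\gamma_1^n\xi,\gamma_1^{-n}\xi)=(g_n\eta_1,g_n\eta_2)\qquad\text{with }g_n\to g.
\]
Fix $n$ so large that $\xi$ is opposite to $g_n\xi^-$, and choose $\omega\in G_1$ with $\omega\xi^+=\xi$ and $\omega\xi^-=g_n\xi^-$. Then $\omega^{-1}g_n\in P^-$. So $z=\omega^{-1}\gamma_1^n\omega$ satisfies $z\xi^+\in P^-\eta_1=\mathcal C$ and $z^{-1}\xi^+\in P^-\eta_2=\mathcal C$. The element $\gamma^n$ is as required.
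\end{proof}

\subsubsection{Proof of Proposition \ref{prop:zero}}

We write $\gamma=\gamma_1\gamma'$ according to $G=G_1\times G'$. Note that $\lev(zg')=\lev(z)g'$ for $z\in N^-P$ and $g'\in G'$.

\emph{Suppose that $G_1$ has rank at least two.} Take $\gamma$ and $z$ from Lemma \ref{lem:both}, and $z_k\to z$ as in \eqref{eq:perturb}. The element $z_k\gamma'$ is conjugate to $\gamma$. So \eqref{eq:start} and Lemma \ref{lem:insert} give
\[
\tfrac9{10}\le\theta\bigl(\lev(z_k)\gamma',u_0-C_0\bigr)+\theta\bigl(\lev(z_k^{-1})\gamma'^{-1},u_0-C_0\bigr)+\tfrac1{10}.
\]
By Lemma \ref{lem:degen} both terms involving $\theta$ tend to zero, a contradiction.

\emph{Suppose that $G_1$ has rank one.} Now $\alpha^\vee=2\varpi_i$ and $L=MA_1\times G'$. The set $N^-wP=wP$ consists of the elements of $G_1$ which send $\xi^+$ to $\xi^-$, and it contains $w$ and $w^{-1}$. For $z\in N^-P$ write $\lev(z)\in Ma_{-\sigma(z)}$. By Lemma \ref{lem:short} there is a $\sigma_0>0$ with
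\begin{equation}\label{eq:end}
\theta(l,u_0-2C_0)\le\tfrac1{10}\qquad\text{for all } l\in Ma_{-\sigma},\ \sigma\ge\sigma_0 .
\end{equation}
By Lemma \ref{lem:degen} there is an open neighbourhood $V=V^{-1}$ of $\{w,w^{-1}\}$ in $G_1$ such that $\sigma(z)\ge\sigma_0$ on $V\cap N^-P$.

Every $g\in G_1$ close enough to $w$ or $w^{-1}$ is conjugate to an element of $V\cap wP$. Indeed, $g\xi^+=n\xi^-$ for some $n\in N^+$ close to $1$, and $n^{-1}gn$ will do. Since $G$ has rank at least two, $G'$ is not trivial, and the projection of the irreducible lattice $\Gamma$ to $G_1$ is dense. So there is a $\gamma\in\Gamma$ such that $\gamma_1$ and $\gamma_1^{-1}$ are conjugate to elements $z$ and $\tilde z$ of $V\cap wP$, respectively. Choose $z_k\to z$ and $\tilde z_k\to\tilde z$ in $V$ as in \eqref{eq:perturb}.

Apply Lemma \ref{lem:insert} to $z_k\gamma'$ with $l=1$. The first term on the right tends to zero by Lemma \ref{lem:degen}. Hence we can fix $k$ such that $l_1=\lev(z_k^{-1})\gamma'^{-1}$ satisfies
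\[
\theta(l_1,u_0-C_0)\ge\tfrac7{10}.
\]
Next apply Lemma \ref{lem:insert} to $\tilde z_j\gamma'^{-1}$, which is conjugate to $\gamma^{-1}$, with $l=l_1$. Again the first term tends to zero. So for large $j$ the element $l_2=\lev(\tilde z_j^{-1})\gamma'l_1$ satisfies
\[
\theta(l_2,u_0-2C_0)\ge\tfrac5{10}.
\]
The components in $G'$ cancel, and $l_2=\lev(\tilde z_j^{-1})\lev(z_k^{-1})\in Ma_{-\sigma}$ with $\sigma\ge2\sigma_0$. This contradicts \eqref{eq:end}. \qed

\subsection{Proof of Theorem \ref{thm:hull} and its corollary}

By Propositions \ref{prop:positive} and \ref{prop:zero}, $\Gamma$ has no tight convex length function. Theorem \ref{thm:hull} thus follows from Lemma \ref{lem:length}.

For the corollary, let $\varphi$ be a homomorphism from $\Gamma$ onto a diffuse group $\Delta$. Since $\Delta$ is torsion-free, $\varphi$ factors through the image of $\Gamma$ in the adjoint group. This image is an irreducible lattice, so it is the convex hull of a finite set. Preimages of convex sets under homomorphisms are convex, so $\Delta$ is also the convex hull of a finite set. By Lemma \ref{lem:ravel} it is trivial. Finally, finite-index subgroups of $\Gamma$ are again irreducible lattices. \qed

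\section{Lattices of rank one}

\subsection{Unipotent isometries}

The following statement is proved in \cite{KR} for the real, complex and quaternionic hyperbolic spaces, building on work of M.~Phillips in the complex case. We give a proof which includes the Cayley plane.

\begin{prop}\label{prop:unip}
Let $X$ be a symmetric space of non-compact type and rank one, and let $g\ne1$ be a unipotent isometry. Then
\begin{equation}\label{eq:max}
\max\bigl(d(p,gq),d(p,g^{-1}q)\bigr)>d(p,q)\qquad\text{for all }p,q\in X.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $g$ lies in the nilpotent group $N$ of an Iwasawa decomposition. This group is abelian or of Heisenberg type \cite{CDKR}. Its elements are pairs $(V,Z)$, with $Z=0$ in the abelian case, and the product is $(V,Z)(V',Z')=(V+V',Z+Z'+\frac12[V,V'])$. In horospherical coordinates $X=N\times(0,\infty)$ the group $N$ acts by left translations. With a suitable normalization the distance is given by
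\[
\cosh^2\frac{d\bigl((n,a),(n',a')\bigr)}2=\frac{\bigl(a+a'+\frac14|V|^2\bigr)^2+|Z|^2}{4aa'},\qquad(V,Z)=n^{-1}n';
\]
see \cite[\S2]{ADY}. Let $g=(V_0,Z_0)$. Then $n^{-1}g^tn'=(V+tV_0,Z+tZ_1)$ for some $Z_1$ independent of $t$, and $Z_1=Z_0$ if $V_0=0$. So $V_0$ and $Z_1$ do not both vanish. The formula shows that $t\mapsto\cosh^2(d(p,g^tq)/2)$ is strictly convex, which implies \eqref{eq:max}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

By Selberg's lemma we may pass to a torsion-free subgroup of finite index, and hence assume that $G$ has trivial centre. A lattice in $G$ is then virtually a direct product of irreducible lattices in normal subgroups of $G$ \cite[Theorem 5.22]{Rag}. If one of these subgroups has rank at least two, the lattice is not virtually diffuse by the corollary. It is then not virtually a product of virtually diffuse groups either, as direct products of diffuse groups are diffuse. So it remains to show that a lattice $\Gamma$ in a simple adjoint group of rank one is virtually diffuse. Here we argue as in \cite{KR}.

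We may assume that $\Gamma$ is neat in the adjoint representation \cite[Theorem 6.11]{Rag}. A parabolic element of $\Gamma$ lies in the stabilizer of a cusp, and this stabilizer has a unipotent subgroup of finite index \cite{GR}. Its eigenvalues are therefore roots of unity, so it is unipotent by neatness.

There is an $\ell_0$, depending only on $X$, such that \eqref{eq:max} holds for all axial isometries with translation length at least $\ell_0$; see \cite[\S5]{Bow} and \cite[\S4.3]{KR}. Only finitely many conjugacy classes of axial elements of $\Gamma$ have smaller translation length \cite[\S4.4]{KR}. By residual finiteness, some normal subgroup $\Gamma'$ of finite index avoids them. Together with Proposition \ref{prop:unip} this shows that every $g\in\Gamma'\setminus\{1\}$ satisfies \eqref{eq:max}.

Fix $o\in X$. If $A\subset\Gamma'$ is finite and non-empty, an element $x\in A$ which maximizes $d(o,xo)$ is not a midpoint of two elements of $A$. Hence $\Gamma'$ is diffuse. \qed

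\end{document}
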